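\documentclass{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage{a4wide}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\K}{\mathcal K}
\newcommand{\MM}{\mathcal M}
\newcommand{\DD}{\mathcal D}
\newcommand{\Lip}{\mathrm{Lip}_b}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Maximal operators on function spaces]{Maximal operators on function spaces of smoothness larger than one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
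We determine the Bessel-potential, Besov and Triebel-Lizorkin spaces of smoothness $s>0$ and integrability $p\in(1,\infty)$ on which the Hardy-Littlewood maximal operator is bounded. The condition is $s<1+1/p$, in every dimension and for every microscopic parameter $q\in[1,\infty]$. For $q<\infty$ the operator is also continuous. The theorems of Kinnunen, Korry and Luiro concern $s\leq 1$. We split the second differences of the maximal function into a product with a characteristic function and a remainder which improves the parameter $q$. The same range is obtained for the spherical maximal operator and, on Besov spaces, for all bounded sublinear operators that commute with translations.
\end{abstract}

\maketitle

\section{Introduction}

A well-known theorem of Kinnunen \cite{Kin} says that for $p\in(1,\infty)$ the Hardy-Littlewood maximal operator
$$Mf(x)=\sup_{r>0}\frac{1}{|B(x,r)|}\int_{B(x,r)}|f(y)|\,dy$$
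is bounded on the Sobolev space $W^{1,p}(\R^d)$. Korry \cite{Ko02, Ko04} extended this to the Bessel-potential spaces $H^{s,p}(\R^d)$ with $0\leq s\leq 1$, and to the Triebel-Lizorkin spaces $F^s_{p,q}(\R^d)$ and Besov spaces $B^s_{p,q}(\R^d)$ with $0<s<1$ and $q\in(1,\infty)$. As $M$ is not linear, continuity is a separate matter. Luiro proved it for $W^{1,p}$ in \cite{Lu07} and for the $F$-spaces in Korry's range in \cite{Lu10}. Later work treats domains, multilinear and fractional variants and exponents $p\leq 1$, see for instance \cite{HO, LXY, LV, PPSS, We20}.

All these results concern smoothness at most one. The basic tool in that range is the inequality $|Mf(\cdot+h)-Mf|\leq M(f(\cdot+h)-f)$, which has no counterpart for second differences. Some restriction on $s$ is indeed unavoidable. Where two different radii compete for the supremum, $Mf$ can have a corner along a hypersurface even if $f$ is smooth. Its gradient then jumps, and this rules out $s\geq 1+1/p$. What remains is the question whether $M$ is bounded for
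$$1<s<1+\frac1p.$$
For the local operator $f\mapsto|f|$ the answer is positive, by the work of Bourdaud $\&$ Meyer \cite{BM} and Oswald \cite{Os}, see also \cite[Section 5.4]{RS}. For $M$, to our knowledge, boundedness has not been established for any $s>1$, even if $d=1$ and $p=2$. The closest results we know are the $L^1$-estimates of second derivatives of the uncentered maximal function in one variable by Temur \cite{Te} and Weigt \cite{We24}, which hold for special classes of functions.\smallskip

In this paper we answer the question. We write $\wt M$ for the uncentered operator, where the supremum runs over all balls containing $x$.

\begin{theorem}\label{thm:1}
Let $d\geq 1$, $p\in(1,\infty)$ and $s>0$. Each of the operators $M$ and $\wt M$ is bounded on $H^{s,p}(\R^d)$ if and only if
$$s<1+\frac1p.$$
In this range they are also continuous.
\end{theorem}

Boundedness is meant in the sense that $\|Mf\|_{H^{s,p}}\leq C\|f\|_{H^{s,p}}$ for all complex-valued $f\in H^{s,p}(\R^d)$. Since $H^{s,p}=F^s_{p,2}$, the theorem is contained in the next one, which also covers the Slobodetskii spaces. It is proved in Section \ref{sec:main}.

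\begin{theorem}\label{thm:2}
Let $d\geq1$, $p\in(1,\infty)$, $q\in[1,\infty]$, $s>0$ and $\mathcal A\in\{F,B\}$. Each of the operators $M$ and $\wt M$ is bounded on $\mathcal A^s_{p,q}(\R^d)$ if and only if $s<1+\frac1p$. In this range they are continuous if $q<\infty$.
\end{theorem}

The new part is the sufficiency of the condition. The obstruction caused by corners is familiar, and we include a proof of necessity in order to cover all limiting cases.

The method also applies to singular averages. For $d\geq 2$ let $M_S$ be the spherical maximal operator, in which the balls $B(x,r)$ are replaced by their boundaries. It is bounded on $L^p(\R^d)$ for $p>\frac{d}{d-1}$, by Stein \cite{St76} and Bourgain \cite{Bou}.

\begin{theorem}\label{thm:3}
Let $d\geq 2$, $p\in(\frac{d}{d-1},\infty)$, $q\in[1,\infty)$ and $s>0$. Then $M_S$ is bounded on $F^s_{p,q}(\R^d)$ if and only if $s<1+\frac1p$, and in this range it is continuous.
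\end{theorem}

On Besov spaces no special structure of the operator is needed. Let $X$ be a Banach space. We call a map $T$ from $L^{p_0}(\R^d;X)$ to the real-valued functions in $L^p(\R^d)$ \emph{bounded and sublinear} if
$$T(f+g)\leq Tf+Tg,\qquad T(\lambda f)=\lambda Tf\quad(\lambda\geq0),\qquad \|Tf\|_p\leq C\|f\|_{p_0}.$$

\begin{theorem}\label{thm:4}
Let $p_0,p\in[1,\infty)$, and let $T:L^{p_0}(\R^d;X)\to L^p(\R^d)$ be bounded and sublinear and commute with translations. Then for $0<s<1+\frac1p$ and $q\in[1,\infty]$ the operator $T$ is bounded from $B^s_{p_0,q}(\R^d;X)$ to $B^s_{p,q}(\R^d)$. It is continuous if $q<\infty$.
\end{theorem}

Examples are, in their respective Lebesgue ranges, the strong and the fractional maximal operator, the heat and Poisson maximal operators, maximal singular integrals of convolution type and the Carleson operator, as well as the map $f\mapsto\|f(\cdot)\|_X$.\smallskip

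We now describe the proofs. Consider the second difference
$$D_hu(x)=u(x+h)-2u(x)+u(x-h).$$
A supremum inherits lower bounds for second differences from its members. This is the classical source of semiconvexity, see \cite{CS}. For $u=Tf$ it controls the negative part of $D_hu$. The positive part can then be compared with a difference of step $nh$, and in $L^p$ this comparison gains the factor $n^{-1-1/p}$. Theorem \ref{thm:4} follows by iteration. But the argument takes the $L^p$-norm at each scale separately, and so it does not reach $H^{s,p}$ for $p\neq2$.

For the $H$- and $F$-spaces we adopt the scheme by which Meyries $\&$ Veraar \cite{MV} prove that $\one_{\R^d_+}$ is a pointwise multiplier on vector-valued Bessel-potential spaces. They split the product into a paraproduct, for which boundedness of the multiplier is enough, and terms that map the largest space $F^s_{p,\infty}$ of the scale into the smallest one, $F^s_{p,1}$. These terms are estimated one line at a time, and only there does the restriction on $s$ arise. The scheme builds on work of Franke \cite{Fr} and of Schmeisser $\&$ Sickel, see \cite{SSS}.

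In our problem the role of the half-space is played by the set on which the maximal function is close to the function itself. For $f\geq0$ and $u=Mf$ we write
\begin{equation}\label{eq:intro-dec}
D_hu=\one_{E_h}D_hf+R_h,\qquad E_h=\{u-f<|D_hf|\}.
\end{equation}
The first term is dominated by $|D_hf|$ and is harmless for every $q$. For the remainder we prove the microscopic improvement
\begin{equation}\label{eq:intro-est}
\Big\|\sum_{k\geq0}2^{sk}[R]_k\Big\|_{p}\leq C\|f\|_{F^s_{p,\infty}},\qquad 0<s<1+\frac1p,
\end{equation}
where $[R]_k$ is a local average of $|R_h|$ over steps of size $2^{-k}$.

Nothing is known about the geometry of $E_h$, and the estimates of \cite{MV} do not apply to it. Instead we show that $u$ nearly solves an obstacle problem: at each point and each scale, either $u$ nearly touches $f$ or $u$ is nearly convex, and the errors are summable over the scales. A related use of convexity off the contact set is made in the variation estimates of Carneiro $\&$ Svaiter \cite{CSv}. We pass from this alternative to \eqref{eq:intro-est} by an inequality for sequences, applied along arithmetic progressions.\smallskip

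Section \ref{sec:prel} collects facts on function spaces and differences. Theorem \ref{thm:4} is proved in Section \ref{sec:besov}. The remainder is estimated in Section \ref{sec:remainder}, and in Section \ref{sec:main} we deduce Theorems \ref{thm:2} and \ref{thm:3}. The inequality for sequences is proved in Appendix \ref{sec:app}.\smallskip

\textbf{Notations.} We write $\|\cdot\|_p$ for the $L^p$-norm over $\R^d$, $a_\pm=\max\{\pm a,0\}$, $p'=\frac{p}{p-1}$, $\N_0=\N\cup\{0\}$, and $e_1,\dots,e_d$ for the unit vectors. The bounded Lipschitz functions on $\R^d$ form the space $\Lip$. The Fourier transform is $\wh f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$. For the kernels $\zeta,\psi,\chi,\gamma$ introduced below, an index denotes dilation, as in $\zeta_k=2^{kd}\zeta(2^k\cdot)$. The positive constants $C$ and $c$ may change from line to line.

\section{Preliminaries}\label{sec:prel}

Unless stated otherwise, $p\in(1,\infty)$ and $q\in[1,\infty]$.

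\subsection{Maximal operators}\label{subsec:max}
Let $\K$ be a nonempty family of Borel probability measures on the closed unit ball. We set
$$A_{\mu,r}f(x)=\int f(x+ry)\,d\mu(y),\qquad M_\K f=\sup_{\mu\in\K,\,r>0}A_{\mu,r}|f|.$$
The uniform distribution on the unit ball gives $M$, and the one on the unit sphere gives $M_S$. The uniform distributions on the closed balls of radius $\frac12$ containing the origin give $\wt M$.

If $f\in\Lip$, then $M_\K f\in\Lip$ and $M_\K f\geq|f|$. Suppose that $\|M_\K f\|_p\leq C\|f\|_p$ for $f\in\Lip\cap L^p$. Since $|M_\K f-M_\K g|\leq M_\K(f-g)$, the operator extends to a Lipschitz map on $L^p$. By monotone convergence the estimate also holds, with the pointwise definition of $M_\K f$, for nonnegative lower semicontinuous $f$. Such functions satisfy $f\leq Mf$ everywhere.

By $M_i$ we denote the one-dimensional centered maximal operator in the direction $e_i$. It is bounded on $L^p(\R^d)$ by Fubini's theorem.

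Let $\zeta(x)=(1+|x|)^{-d-1}$. Then
\begin{equation}\label{eq:zeta}
\zeta_k*|g|(x+h)\leq C\,\zeta_k*|g|(x)\leq C\,Mg(x),\qquad |h|\leq2^{-k}.
\end{equation}
Moreover, uniformly in the choice of integers $j_k$,
\begin{equation}\label{eq:FS}
\|(\zeta_{j_k}*g_k)_{k\geq0}\|_{L^p(\ell^q)}\leq C\|(g_k)_{k\geq0}\|_{L^p(\ell^q)}.
\end{equation}
For $q>1$ this follows from the Fefferman-Stein inequality \cite{FS}. For $q=1$ one integrates against $0\leq\phi\in L^{p'}$ and uses $\zeta_j*\phi\leq CM\phi$.

\subsection{Function spaces}
Fix a Schwartz function $\varphi$ with $\wh\varphi(\xi)=1$ for $|\xi|\leq1$ and $\wh\varphi(\xi)=0$ for $|\xi|\geq\frac32$. Let $S_0$ be the Fourier multiplier with symbol $\wh\varphi$, and for $k\geq1$ let $S_k$ have the symbol $\wh\varphi(2^{-k}\cdot)-\wh\varphi(2^{1-k}\cdot)$. The series $\sum_kS_kf$ converges to $f$ in $L^p$ if $f\in L^p$, and uniformly if $f\in\Lip$. We also fix $\psi$ with $\wh\psi\in C_c^\infty(\R^d\setminus\{0\})$ and $\wh\psi(\xi)=1$ for $\frac12\leq|\xi|\leq\frac32$. Then $S_kf=\psi_k*S_kf$ for $k\geq1$.

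The continuity assertions require slightly more general smoothness than $2^{sk}$. We call a sequence $\sigma=(\sigma_k)_{k\geq0}$ \emph{admissible}, with exponents $0<s_0\leq s_1<2$, if
$$\sigma_0=1,\qquad 2^{s_0}\leq\sigma_{k+1}/\sigma_k\leq2^{s_1},\qquad k\geq0.$$
Constants will depend on $\sigma$ only through $s_0$ and $s_1$. For $\lambda,\alpha>0$ and $H\geq 0$, comparison with geometric series gives
\begin{equation}\label{eq:geom}
\sum_{k:\,\sigma_k\lambda\leq H}\sigma_k\lambda\leq CH,\qquad\sum_{k:\,\sigma_k\lambda>H}\Big(\frac{H}{\sigma_k\lambda}\Big)^\alpha\leq C_\alpha.
\end{equation}

The space $F^\sigma_{p,q}$ consists of all $f\in L^p$ for which
$$\|f\|_{F^\sigma_{p,q}}=\|(\sigma_kS_kf)_{k\geq0}\|_{L^p(\ell^q)}$$
is finite. One has $\|f\|_p\leq C\|f\|_{F^\sigma_{p,\infty}}\leq C\|f\|_{F^\sigma_{p,q}}$. For Besov spaces, where we allow $p=1$ and values in a Banach space, we use the norm
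$$\|f\|_{B^\sigma_{p,q}}=\|f\|_p+\|(\sigma_k\omega_p(f,2^{-k}))_{k\geq0}\|_{\ell^q},\qquad\omega_p(f,t)=\sup_{|h|\leq t}\|D_hf\|_p.$$
For $\sigma_k=2^{sk}$ with $0<s<2$ these are the usual spaces $F^s_{p,q}$ and $B^s_{p,q}$, and $F^s_{p,2}=H^{s,p}$. See \cite[Sections 2.5.6 and 2.5.12]{Tri}, and \cite[Section 2]{MV} for the vector-valued case.

The following lemma reduces continuity to boundedness. It is a form of the frequency envelope argument, cf. \cite{Tao}.

\begin{lemma}\label{lem:envelope}
Let $\mathcal A\in\{F,B\}$, $q<\infty$ and $0<s<s_1<2$.
\begin{itemize}
\item[(a)] If $f_\nu\to f$ in $\mathcal A^s_{p,q}$, then there is an admissible $\sigma$ with exponents $s,s_1$ such that $2^{-sk}\sigma_k$ is nondecreasing and unbounded, and $f,f_1,f_2,\dots$ are bounded in $\mathcal A^\sigma_{p,q}$.
\item[(b)] If $g,g_1,g_2,\dots$ are bounded in $\mathcal A^\sigma_{p,q}$ for such a $\sigma$ and $g_\nu\to g$ in $L^p$, then $g_\nu\to g$ in $\mathcal A^s_{p,q}$.
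\end{itemize}
\end{lemma}

\begin{proof}
By the $K$-tail of a function we mean the part of its $\mathcal A^s_{p,q}$-norm formed with the indices $k\geq K$. As $q<\infty$, the $K$-tails of $f,f_1,f_2,\dots$ tend to zero uniformly. Choose $1\leq K_1<K_2<\dots$ such that their $K_i$-tails are at most $8^{-i}$. Then $\sigma_k=2^{sk}2^{(s_1-s)\#\{i:\,K_i\leq k\}}$ has the properties in (a). In (b), the $K$-tail of $g_\nu-g$ is at most $C2^{sK}/\sigma_K$, and the rest of the norm is at most $C_K\|g_\nu-g\|_p$.
\end{proof}

\subsection{Second differences}
For $N\in\N$ one has the elementary identities
\begin{equation}\label{eq:fejer}
D_{Nh}u(x)=\sum_{|j|<N}(N-|j|)D_hu(x+jh),\qquad\sum_{|j|<N}(N-|j|)=N^2.
\end{equation}
Let $\chi$ be a Schwartz function with $\wh\chi(\xi)=1$ for $|\xi|\leq\frac32$. From $S_jg=\chi_j*S_jg$ and Taylor's formula for $\chi_j$ we get
\begin{equation}\label{eq:taylor}
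|D_hS_jg|\leq C(2^j|h|)^2\,\zeta_j*|S_jg|,\qquad |h|\leq2^{-j}.
\end{equation}

Let $\Sigma$ be the union of the segments $\{te_i:\frac12\leq t\leq1\}$, $i=1,\dots,d$, with arc length $dz$. For a family of functions $g=(g_h)_{h\in\R^d}$ we set
$$[g]_k=\int_\Sigma\zeta_k*|g_{2^{-k}z}|\,dz.$$
The next two lemmas are versions of the usual difference norm and of Haj\l asz' pointwise inequality \cite{Ha}. We prove them in the form in which they are needed.

\begin{lemma}\label{lem:norm}
Let $\sigma$ be admissible. For $u\in L^p$ the quantities
$$\|u\|_{F^\sigma_{p,q}}\qquad\text{and}\qquad\|u\|_p+\|(\sigma_k[Du]_k)_{k\geq0}\|_{L^p(\ell^q)}$$
are comparable.
\end{lemma}

\begin{proof}
The function $b(\xi)=\int_\Sigma2(\cos(z\cdot\xi)-1)\,dz$ is smooth, and it is negative for $\xi\neq0$. Hence $\wh\gamma=(\wh\varphi-\wh\varphi(2\,\cdot))/b$ belongs to $C_c^\infty$. For $k\geq1$ we have $S_ku=\gamma_k*\int_\Sigma D_{2^{-k}z}u\,dz$, and so $|S_ku|\leq C[Du]_k$. This gives one inequality.

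For the other one put $g_j=\sigma_j|S_ju|$, with $g_j=0$ for $j<0$, and expand $u=\sum_jS_ju$. Using \eqref{eq:taylor} for $j\leq k$ and \eqref{eq:zeta} for $j>k$ we find
$$\sigma_k[Du]_k\leq C\sum_{m\geq0}2^{-(2-s_1)m}\zeta_k*\zeta_{k-m}*g_{k-m}+C\sum_{m\geq1}2^{-s_0m}\zeta_k*g_{k+m}.$$
Now apply \eqref{eq:FS} for each $m$.
\end{proof}

\begin{lemma}\label{lem:pointwise}
Let $\sigma$ be admissible and $g\in\Lip$. Suppose that $\sigma_j|S_jg|\leq\Gamma$ for all $j\geq 0$, where $\Gamma$ is measurable. Then for all $x\in\R^d$, $k\geq0$ and $|h|\leq2^{-k}$,
$$\sigma_k|D_hg(x)|\leq C\big(M\Gamma(x-h)+M\Gamma(x)+M\Gamma(x+h)\big).$$
\end{lemma}

\begin{proof}
Since $S_jg$ is continuous, $|S_jg|\leq\sigma_j^{-1}M\Gamma$ everywhere. We use this for $j>k$. For $j\leq k$ we have $|D_hS_jg(x)|\leq C4^{j-k}\sigma_j^{-1}M\Gamma(x)$ by \eqref{eq:taylor}. It remains to note that $\sum_j\min\{1,4^{j-k}\}\sigma_j^{-1}\leq C\sigma_k^{-1}$.
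\end{proof}

\section{Sublinear operators on Besov spaces}\label{sec:besov}

The following proof shows in the simplest setting where the number $1+\frac1p$ comes from.

\begin{proposition}\label{prop:besov}
Let $T$ be as in Theorem \ref{thm:4}, and let $\sigma$ be admissible with $s_1<1+\frac1p$. Then $\|Tf\|_{B^\sigma_{p,q}}\leq C\|f\|_{B^\sigma_{p_0,q}}$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $u=Tf$. Applying $T$ to $2f=f(\cdot+h)+f(\cdot-h)-D_hf$ gives $D_hu\geq-T(-D_hf)$. Therefore
$$\|(D_hu)_-\|_p\leq C\|D_hf\|_{p_0}.$$
Let $n\in\N$. By $|a|=a+2a_-$ and \eqref{eq:fejer} with $N=2n$,
$$n\sum_{|j|\leq n}|D_hu(x+jh)|\leq D_{2nh}u(x)+2\sum_{|j|<2n}(2n-|j|)(D_hu)_-(x+jh).$$
The sum on the left is at least $(\sum_{|j|\leq n}|D_hu(x+jh)|^p)^{1/p}$, and this function has the $L^p$-norm $(2n+1)^{1/p}\|D_hu\|_p$. We obtain
\begin{equation}\label{eq:besov-rec}
n^{1+1/p}\|D_hu\|_p\leq\|D_{2nh}u\|_p+Cn^2\|D_hf\|_{p_0}.
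\end{equation}

\emph{Step 2.} Choose $n=2^{m-1}$ so large that $(2n)^{s_1}n^{-1-1/p}\leq\frac12$. The numbers $a_k=\sigma_k\omega_p(u,2^{-k})$ satisfy $a_k\leq4\sigma_k\|u\|_p$, and \eqref{eq:besov-rec} yields
$$a_k\leq\tfrac12a_{k-m}+C\sigma_k\omega_{p_0}(f,2^{-k}),\qquad k\geq m.$$
Take the $\ell^q$-norm over $m\leq k\leq K$, absorb the first term on the right, and let $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:4}]
Boundedness is the case $\sigma_k=2^{sk}$ of the proposition. Since $-T(g-f)\leq Tf-Tg\leq T(f-g)$, the operator $T$ is continuous from $L^{p_0}$ to $L^p$. Continuity on the Besov spaces now follows from the proposition and Lemma \ref{lem:envelope}, with any $s_1\in(s,1+\frac1p)$.
\end{proof}

\section{Estimates of the remainder}\label{sec:remainder}

In this section $\sigma$ is admissible with $s_1<1+\frac1p$.

\subsection{The decomposition}
Let $f,u\in\Lip\cap L^p$ be real-valued, and assume that
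$$v=u-f\geq0.$$
We do not yet require that $u$ is a maximal function. As in \eqref{eq:intro-dec} we set
\begin{equation}\label{eq:R}
R_h=D_hu-\one_{\{|D_hf|>v\}}D_hf=D_hv+\one_{\{|D_hf|\leq v\}}D_hf.
\end{equation}
The function
$$\kappa_h=\min\{(D_hu)_-,v\}$$
vanishes precisely where $u=f$ or $D_hu\geq0$. We define the \emph{defect} of the pair $(u,f)$ by
$$\DD(u,f)=\Big\|\sum_{k\geq0}\sigma_k\int_\Sigma\kappa_{2^{-k}z}\,dz\Big\|_p.$$

\subsection{The microscopic improvement}
In the first estimate below the scales are summed in $\ell^1$ on the left, whereas $f$ is only measured in $F^\sigma_{p,\infty}$.

\begin{proposition}\label{prop:remainder}
For $f$ and $u$ as above one has
\begin{equation}\label{eq:remainder}
\Big\|\sum_{k\geq0}\sigma_k[R]_k\Big\|_p\leq C\big(\|u\|_p+\|f\|_{F^\sigma_{p,\infty}}+\DD(u,f)\big).
\end{equation}
Consequently, for all $q\in[1,\infty]$,
\begin{equation}\label{eq:obstacle}
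\|u\|_{F^\sigma_{p,q}}\leq C\big(\|u\|_p+\|f\|_{F^\sigma_{p,q}}+\DD(u,f)\big).
\end{equation}
\end{proposition}

\begin{proof}
As $[Du]_k\leq[Df]_k+[R]_k$, the second estimate follows from the first one and Lemma \ref{lem:norm}. We prove \eqref{eq:remainder} by duality, treating each segment of $\Sigma$ separately. So fix a direction $e=e_i$ and a function $\phi\geq0$ with $\|\phi\|_{p'}=1$.

\emph{Step 1.} Since $s_1<2-\frac1{p'}$, there is $\rho\in(1,p')$ with $s_1<2-\frac1\rho$. Define
$$\phi_k(x)=\sup_{\lambda\geq2^{-k}}\Big(\frac1{2\lambda}\int_{-\lambda}^\lambda(M\phi)^\rho(x+\tau e)\,d\tau\Big)^{1/\rho},\qquad\Phi=\big(M_i((M\phi)^\rho)\big)^{1/\rho}.$$
Then $\phi_k\leq\phi_{k+1}\leq\Phi$ and $\|\Phi\|_{p'}\leq C$. By \eqref{eq:zeta} we have $\zeta_k*\phi(x)\leq CM\phi(x+\tau e)$ for $|\tau|\leq2^{-k}$, and hence $\zeta_k*\phi\leq C\phi_k$. For $t\in[\frac12,1]$ put
$$I_k(t)=\int_{\R^d}|R_{t2^{-k}e}|\,\phi_k\,dx.$$
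It thus suffices to bound $\int_{1/2}^1\sum_k\sigma_kI_k(t)\,dt$ by the right-hand side of \eqref{eq:remainder}. Note that $|R_h|\leq|D_hv|+v$, so that
\begin{equation}\label{eq:apriori}
I_k(t)\leq C\|v\|_p,\qquad k\geq0.
\end{equation}

Let $n=2^{m-1}$, where $m\in\N$ is chosen below. For $k\geq m+2$ we have
\begin{equation}\label{eq:weights}
\phi_k(x+\tau e)\leq(14n)^{1/\rho}\phi_{k-m-2}(x),\qquad|\tau|\leq13n2^{-k}.
\end{equation}
Indeed, if $\lambda\geq2^{-k}$, then $[\tau-\lambda,\tau+\lambda]\subset[-14n\lambda,14n\lambda]$ and $14n\lambda\geq2^{-(k-m-2)}$.

\emph{Step 2.} Let $\eps=2^{-11}n^{-2}$ and
$$\eta_h=\kappa_h+v\one_{\{|D_hf|>\eps v\}}.$$
At a point where $v>\eta_h$ the characteristic function vanishes and $\kappa_h=(D_hu)_-$. At every point we therefore have
$$v\leq\eta_h,\qquad\text{or else}\qquad|D_hf|\leq\eps v\ \text{ and }\ D_hu\geq-\eta_h.$$
This is the hypothesis of Lemma \ref{lem:discrete} for the restrictions of $f$, $v$ and $\eta_h$ to $x+h\Z$. For all $x$ the lemma gives
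\begin{equation}\label{eq:lattice}
\sum_{|j|\leq n}|R_h(x+jh)|\leq\frac{24}{n^2}\sum_{|l|\leq4n}\big(|R_{2nh}|+|R_{8nh}|\big)(x+lh)+C_n\sum_{|l|\leq12n}\eta_h(x+lh).
\end{equation}

Let $h=t2^{-k}e$ with $k\geq m+2$, and set $\Psi(x)=\max_{|j|\leq n}\phi_k(x+jh)$. By translation invariance of the integral,
$$(2n+1)I_k(t)\leq\int_{\R^d}\Psi(x)\sum_{|j|\leq n}|R_h(x+jh)|\,dx.$$
By \eqref{eq:weights}, $\Psi(x)\leq(14n)^{1/\rho}\phi_{k-m-2}(x+lh)$ for all $|l|\leq12n$. We insert \eqref{eq:lattice} and use $\phi_{k-m-2}\leq\phi_{k-m}\leq\Phi$, to the result
$$I_k(t)\leq C_0n^{\frac1\rho-2}\big(I_{k-m}(t)+I_{k-m-2}(t)\big)+C_n\int_{\R^d}\eta_{t2^{-k}e}\,\Phi\,dx,$$
with an absolute constant $C_0$. Now fix $n$ so large that $C_0n^{\frac1\rho-2}(8n)^{s_1}\leq\frac14$. Then
$$\sigma_kI_k(t)\leq\tfrac14\big(\sigma_{k-m}I_{k-m}(t)+\sigma_{k-m-2}I_{k-m-2}(t)\big)+C\sigma_k\int_{\R^d}\eta_{t2^{-k}e}\,\Phi\,dx.$$
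We sum over $m+2\leq k\leq K$, absorb the first terms on the right by means of \eqref{eq:apriori}, and let $K\to\infty$. After integration in $t$, H\"older's inequality yields
\begin{equation}\label{eq:absorbed}
\int_{1/2}^1\sum_{k\geq0}\sigma_kI_k(t)\,dt\leq C\|v\|_p+C\Big\|\sum_{k\geq0}\sigma_k\int_{1/2}^1\eta_{t2^{-k}e}\,dt\Big\|_p.
\end{equation}

\emph{Step 3.} The summand $\kappa_h$ of $\eta_h$ contributes at most $C\DD(u,f)$ to \eqref{eq:absorbed}. For the other summand fix $a\in(1,p)$ and let $G=M(\sup_j\sigma_j|S_jf|)$. By Lemma \ref{lem:pointwise},
$$\sigma_k\Big(\int_{1/2}^1|D_{t2^{-k}e}f|^a\,dt\Big)^{1/a}\leq\eps H,\qquad\text{where }\ H=C\eps^{-1}\big(G+(M_i(G^a))^{1/a}\big).$$
At points with $v>0$, Chebyshev's inequality and \eqref{eq:geom} with $\alpha=a-1$ give
$$\sum_{k\geq0}\sigma_kv\int_{1/2}^1\one_{\{|D_{t2^{-k}e}f|>\eps v\}}\,dt\leq\sum_{k\geq0}\sigma_kv\min\Big\{1,\Big(\frac H{\sigma_kv}\Big)^a\Big\}\leq CH.$$
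Where $v=0$ the left-hand side vanishes. Since $\|H\|_p\leq C\|f\|_{F^\sigma_{p,\infty}}$, this proves \eqref{eq:remainder}.
\end{proof}

As a first consequence we record the theorem of Bourdaud $\&$ Meyer, which we need for admissible sequences.

\begin{corollary}\label{cor:modulus}
For complex-valued $f\in\Lip\cap L^p$ one has $\|\,|f|\,\|_{F^\sigma_{p,q}}\leq C\|f\|_{F^\sigma_{p,q}}$.
\end{corollary}

\begin{proof}
Let $f$ be real-valued and $u=f_+$. If $u(x)>f(x)$, then $u(x)=0$ and hence $D_hu(x)\geq0$. Thus $\DD(u,f)=0$, and \eqref{eq:obstacle} gives $\|f_+\|_{F^\sigma_{p,q}}\leq C\|f\|_{F^\sigma_{p,q}}$. In general we use $|f|=\frac12\int_0^{2\pi}(\operatorname{Re}(e^{i\tau}f))_+\,d\tau$ and Minkowski's inequality.
\end{proof}

\subsection{The defect of a maximal function}
Let $\K$ be a family as in Section \ref{subsec:max}. For $r>0$ let $l(r)$ be the smallest $l\in\N_0$ with $2^{-l}\leq r$. For $\theta>0$ we set
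$$\Gamma_\theta f=\sup_{\mu\in\K,\,r>0,\,j\geq0}\sigma_j2^{\theta(j-l(r))_+}|A_{\mu,r}S_jf|.$$
An estimate of this function expresses that averages of radius $r$ damp the frequencies above $1/r$.

\begin{proposition}\label{prop:defect}
Let $0<\theta\leq\frac1{p'}$ and $0\leq f\in\Lip\cap L^p$, and assume that $\Gamma_\theta f\in L^p$. Then $u=M_\K f$ satisfies
$$\|u\|_p+\DD(u,f)\leq C\|\Gamma_\theta f\|_p.$$
\end{proposition}

\begin{proof}
Write $\Gamma=\Gamma_\theta f$. This function is lower semicontinuous, so $\Gamma\leq M\Gamma$. Letting $r\to0$ we see that $\sigma_j|S_jf|\leq\Gamma$. Further, $u\leq\sum_j\sigma_j^{-1}\Gamma$, which gives the estimate of $\|u\|_p$.

\emph{Step 1.} Let $\mu\in\K$, $r>0$ and $l=l(r)$. We claim that
\begin{equation}\label{eq:radial}
|A_{\mu,2r}f-2A_{\mu,r}f+f|\leq C_1\sigma_l^{-1}M\Gamma.
\end{equation}
Expand $f=\sum_jS_jf$. A term with $j\geq l$ contributes at most $4\sigma_j^{-1}\Gamma$. If $j<l$, then $r<2^{1-l}\leq2^{-j}$. By \eqref{eq:taylor} and \eqref{eq:zeta} the contribution at $x$ is then
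$$\Big|\int D_{ry}S_jf(x+ry)\,d\mu(y)\Big|\leq C4^{j-l}\sigma_j^{-1}M\Gamma(x).$$
Summation gives \eqref{eq:radial}. We put $H=2C_1M\Gamma$.

The sequence $(\sigma_j2^{\theta(j-l)_+})_{j\geq0}$ is admissible with exponents $s_0$ and $s_1+\theta<2$. We apply Lemma \ref{lem:pointwise} with this sequence to $g=A_{\mu,r}f$. For $k\geq l$ and $|h|\leq2^{-k}$ it gives
\begin{equation}\label{eq:smooth}
\sigma_k|D_hA_{\mu,r}f(x)|\leq C2^{-\theta(k-l)}\big(H(x-h)+H(x)+H(x+h)\big).
\end{equation}

\emph{Step 2.} Fix $x$ with $v(x)=u(x)-f(x)>0$. For $0<\delta\leq v(x)/4$ choose $\mu$ and $r$ with $A_{\mu,r}f(x)\geq u(x)-\delta$, and let $l=l(r)$. Since $A_{\mu,2r}f(x)\leq u(x)$,
$$v(x)=2u(x)-u(x)-f(x)\leq2A_{\mu,r}f(x)-A_{\mu,2r}f(x)-f(x)+2\delta.$$
By \eqref{eq:radial} this implies $\sigma_lv(x)\leq H(x)$. In other words, a nearly optimal radius cannot be small unless $v(x)$ is small.

Suppose that $\sigma_kv(x)>H(x)$. Then $k>l$, and
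$$4^{l-k}\leq\frac{\sigma_l}{\sigma_k}\leq\frac{H(x)}{\sigma_kv(x)}.$$
As $u\geq A_{\mu,r}f$ everywhere, we have $D_hu(x)\geq D_hA_{\mu,r}f(x)-2\delta$. We use \eqref{eq:smooth} and let $\delta\to0$. For $|h|\leq2^{-k}$ we get
\begin{equation}\label{eq:almost-convex}
\sigma_k(D_hu)_-(x)\leq C\Big(\frac{H(x)}{\sigma_kv(x)}\Big)^{\theta/2}\big(H(x-h)+H(x)+H(x+h)\big).
\end{equation}

\emph{Step 3.} For those $k$ with $\sigma_kv(x)\leq H(x)$ we use $\kappa_h\leq v$, and for the others we use \eqref{eq:almost-convex}. By \eqref{eq:geom},
$$\sum_{k\geq0}\sigma_k\int_\Sigma\kappa_{2^{-k}z}(x)\,dz\leq C\Big(H(x)+\sum_{i=1}^dM_iH(x)\Big).$$
This is trivially true if $v(x)=0$. Taking $L^p$-norms finishes the proof.
\end{proof}

\section{Maximal operators}\label{sec:main}

It remains to estimate $\Gamma_\theta f$. In the first two subsections $\sigma$ is any admissible sequence, and we write $G=\sup_j\sigma_j|S_jf|$, so that $\|G\|_p=\|f\|_{F^\sigma_{p,\infty}}$.

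\subsection{Averages over balls}
As in \cite{MV}, we use that a characteristic function has smoothness $1/b$ in $L^b$ for every finite $b$.

\begin{lemma}\label{lem:balls}
Suppose there is $\Lambda>0$ such that each $\mu\in\K$ has a density $K$ with
\begin{equation}\label{eq:kernel}
0\leq K\leq\Lambda,\qquad\|K(\cdot+y)-K\|_1\leq\Lambda|y|,\quad y\in\R^d.
\end{equation}
Then $\|\Gamma_\theta f\|_p\leq C\|f\|_{F^\sigma_{p,\infty}}$ for $0<\theta<\frac1{p'}$.
\end{lemma}

\begin{proof}
Write $\theta=1/a'$ with $a\in(1,p)$, and let $G^*=(M(G^a))^{1/a}$. We show that $\Gamma_\theta f\leq CG^*$. Let $l=l(r)$. For $j\leq l$ it is enough to note that $\sigma_j|A_{\mu,r}S_jf|\leq CMG\leq CG^*$. For $j>l$ we use $S_jf=\psi_j*S_jf$ and $\int\psi_j=0$ to write
$$A_{\mu,r}S_jf(x)=\int_{\R^d}\psi_j(z)\int_{\R^d}\big(K(y+z/r)-K(y)\big)S_jf(x+ry)\,dy\,dz.$$
The difference of the densities is supported in $\{|y|\leq1+|z|/r\}$, and by \eqref{eq:kernel} its $L^{a'}$-norm is at most $\Lambda(|z|/r)^\theta$. H\"older's inequality and $1/r\leq2^l\leq 2^j$ give
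$$\sigma_j|A_{\mu,r}S_jf(x)|\leq CG^*(x)\int_{\R^d}|\psi_j(z)|(2^l|z|)^\theta(1+2^j|z|)^{d}\,dz\leq C2^{-\theta(j-l)}G^*(x).$$
As $a<p$, we have $\|G^*\|_p\leq C\|G\|_p$, and the assertion follows.
\end{proof}

The families defining $M$ and $\wt M$ satisfy \eqref{eq:kernel}.

\subsection{Averages over spheres}
Let $d\geq2$ and $\frac d{d-1}<p<\infty$, and write $A_r$ for the spherical mean of radius $r$. Besides the $L^p$-boundedness of $M_S$ we use the frequency localized estimate behind it: there is $\beta>0$ such that
\begin{equation}\label{eq:spherical}
\Big\|\sup_{1\leq r\leq2}|A_r(\psi_m*g)|\Big\|_p\leq C2^{-\beta m}\|g\|_p,\qquad m\geq0.
\end{equation}
See \cite[Section XI.3]{St93} for $d\geq3$, and \cite{Bou, MSS} for $d=2$.

\begin{lemma}\label{lem:spheres}
Let $\K$ consist of the uniform distribution on the unit sphere, and let $q<\infty$. Then $\|\Gamma_\theta f\|_p\leq C\|f\|_{F^\sigma_{p,q}}$ for $0<\theta<\frac\beta{q+1}$.
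\end{lemma}

\begin{proof}
For a sequence of functions $g=(g_j)_{j\geq1}$ and $m\geq0$ define
$$U_mg=\sup_{j\geq1}\ \sup_{2^m\leq2^jr\leq2^{m+1}}|A_r(\psi_j*g_j)|.$$
We have $U_mg\leq CM_SM(\sup_j|g_j|)$. Together with \eqref{eq:spherical}, rescaled for each $j$, this shows
$$\|U_mg\|_p\leq C\|g\|_{L^p(\ell^\infty)},\qquad\|U_mg\|_p\leq C2^{-\beta m}\|g\|_{L^p(\ell^p)}.$$
Now let $g_j=\sigma_jS_jf$ and $N(x)=\|(g_j(x))_{j\geq 1}\|_{\ell^q}$. For $0<\lambda\leq1$ split $g_j$ into the parts where $|g_j|\leq\lambda N$ and where $|g_j|>\lambda N$. The first sequence has $\ell^\infty$-norm at most $\lambda N$. At each point the second one has at most $\lambda^{-q}$ nonzero terms, so its $\ell^p$-norm is at most $\lambda^{-q}N$. The choice $\lambda=2^{-\beta m/(q+1)}$ gives
$$\|U_mg\|_p\leq C2^{-\beta m/(q+1)}\|f\|_{F^\sigma_{p,q}}.$$
If $j>l(r)$, then $j\geq1$ and $1\leq 2^{j-l(r)}\leq2^jr$. Hence $\Gamma_\theta f\leq M_SG+\sum_{m\geq0}2^{\theta(m+1)}U_mg$, and the assertion follows.
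\end{proof}

\subsection{Boundedness and continuity}

\begin{proof}[Proof of the positive assertions in Theorems \ref{thm:2} and \ref{thm:3}]
The Besov case is contained in Theorem \ref{thm:4}. For the $F$-spaces let $\MM$ be one of $M$, $\wt M$, $M_S$, with $p$ and $q$ as in the respective theorem. Let $\sigma$ be admissible with $s_1<1+\frac1p$. We show that
\begin{equation}\label{eq:final}
\|\MM f\|_{F^\sigma_{p,q}}\leq C\|f\|_{F^\sigma_{p,q}},\qquad f\in F^\sigma_{p,q}.
\end{equation}
For $0\leq f\in\Lip$ this follows from \eqref{eq:obstacle}, Proposition \ref{prop:defect} and Lemma \ref{lem:balls} or \ref{lem:spheres}, with a small $\theta>0$. Since $\MM f=\MM|f|$, Corollary \ref{cor:modulus} removes the assumption $f\geq0$.

For general $f$ let $f_N=2^{Nd}\varphi(2^N\cdot)*f$. Then $f_N\in\Lip$, $f_N\to f$ in $L^p$ and $\|f_N\|_{F^\sigma_{p,q}}\leq\|\varphi\|_1\|f\|_{F^\sigma_{p,q}}$. As $\MM$ is continuous on $L^p$, we have $S_k\MM f_N\to S_k\MM f$ pointwise for each $k$. Fatou's lemma gives \eqref{eq:final}.

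The choice $\sigma_k=2^{sk}$ yields boundedness on $F^s_{p,q}$. For $q<\infty$, continuity follows from \eqref{eq:final} and Lemma \ref{lem:envelope}.
\end{proof}

\begin{remark}
For $M$ and $\wt M$ we have only used \eqref{eq:kernel}. The positive assertions of Theorem \ref{thm:2} therefore also hold for the centered and uncentered maximal operators formed with cubes parallel to the axes, or with the dilates of any fixed convex body.
\end{remark}

\subsection{Corners}

\begin{lemma}\label{lem:corner}
Let $\MM$ be one of $M$, $\wt M$, $M_S$. There are $0\leq f\in C_c^\infty(\R^d)$ and $c>0$ such that $u=\MM f$ is positive on $\{|x|<3\}$ and
$$D_{te_d}u(x)\geq ct\qquad\text{for }\ 0<t\leq\tfrac12,\quad|x|=\tfrac32,\quad x_d\geq1.$$
\end{lemma}

\begin{proof}
In each of the three cases $\MM$ preserves radial functions, the family $\K$ is weakly compact, and its members have no atoms. Moreover, for bounded $g$ with bounded support,
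\begin{equation}\label{eq:far}
|A_{\mu,r}g|\leq C_g/r,\qquad r\geq1,\quad\mu\in\K.
\end{equation}

\emph{Step 1.} Let $f_1\geq0$ be smooth, radial and supported in $\{|y|\leq3\}$, with $y\cdot\nabla f_1(y)<0$ for $0<|y|<3$. Put $u_1=\MM f_1$ and $c_1=\min_{|x|\leq2}f_1(x)>0$. Consider the triples $(x,\mu,r)$ with $1\leq|x|\leq2$, $\mu\in\K$, $r\geq0$ and $A_{\mu,r}f_1(x)\geq c_1$. By \eqref{eq:far} they form a compact set, and for each such $x$ the value $u_1(x)$ is attained at one of them. For these triples and $\lambda\in[\frac12,1]$ we have
$$\frac{d}{d\lambda}A_{\mu,\lambda r}f_1(\lambda x)=\int(x+ry)\cdot\nabla f_1(\lambda(x+ry))\,d\mu(y)<0,$$
because the set $\{y:0<|x+ry|<3\}$ has positive $\mu$-measure. By compactness the derivative is bounded away from zero. Since $u_1$ is radial, there is $c_0>0$ with
\begin{equation}\label{eq:slope}
u_1(y)-u_1(x)\geq c_0(|x|-|y|),\qquad1\leq|y|\leq|x|\leq2.
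\end{equation}

\emph{Step 2.} Let $f_2\geq0$ be smooth, radial, supported in $\{1\leq|y|\leq3\}$ and equal to one on $\{\frac32\leq|y|\leq\frac52\}$. For $L\geq8$ and $b\geq0$ set
$$f=f_1+bf_2(\cdot/L),\qquad u_2=\sup_{\mu\in\K,\,r\geq L/2}A_{\mu,r}f.$$
On $\{|x|\leq2\}$ the averages with $r\leq L/2$ do not see the second summand of $f$. So $u=\max\{u_1,u_2\}$ on this set. The centered average of radius $2L$ shows that $u_2\geq c_2b$ there, with $c_2>0$ independent of $L$. For $b=0$ and large $L$ we have $u_2<c_1$ by \eqref{eq:far}. As $u_2$ is radial and depends continuously on $b$, we can choose $b\leq\|f_1\|_\infty/c_2$ such that $u_1=u_2$ on the sphere $\{|x|=\frac32\}$. Applying \eqref{eq:far} to $\nabla f_1$, we see that $u_2$ has Lipschitz constant at most $C/L$. We fix $L$ such that this is at most $c_0/4$.

For $x$ and $t$ as in the statement one has $1\leq|x-te_d|\leq\frac32-\frac t2$. Hence, by \eqref{eq:slope},
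$$D_{te_d}u(x)\geq\big(u_1(x-te_d)-u_1(x)\big)+\big(u_2(x+te_d)-u_2(x)\big)\geq\frac{c_0t}{2}-\frac{c_0t}{4}.$$
Finally, $u\geq f_1>0$ on $\{|x|<3\}$.
\end{proof}

\begin{proof}[Proof of necessity in Theorems \ref{thm:2} and \ref{thm:3}]
Let $s_*=1+\frac1p$, and take $f$ and $u$ from Lemma \ref{lem:corner}. Since $u$ is Lipschitz, for $x$ and $t$ as in the lemma we have
\begin{equation}\label{eq:line}
\int_{-t}^t|D_{te_d}u(x+\tau e_d)|^p\,d\tau\geq ct^{s_*p}.
\end{equation}

\emph{Step 1.} Suppose that $u\in F^{s_*}_{p,\infty}$. By Lemma \ref{lem:pointwise} there is $H\in L^p$ such that for $t=2^{-k}$ the left-hand side of \eqref{eq:line} is at most $t^{s_*p}\int_{-2t}^{2t}H(x+\tau e_d)^p\,d\tau$. By Fubini's theorem we can choose $x$ such that $H^p$ is integrable on the line $x+\R e_d$. This contradicts \eqref{eq:line} as $k\to\infty$. Hence $u\notin F^s_{p,q}$ for all $s\geq s_*$ and all $q$.

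\emph{Step 2.} Integrating \eqref{eq:line} over the lines gives
\begin{equation}\label{eq:ball}
\|D_{te_d}u\|_{L^p(B(0,2))}\geq ct^{s_*},\qquad0<t\leq\tfrac12.
\end{equation}
Thus $u\notin B^{s_*}_{p,q}$ for $q<\infty$, and $u\notin B^s_{p,q}$ for $s>s_*$ and all $q$.

\emph{Step 3.} It remains to consider $B^{s_*}_{p,\infty}$. For $J\in\N$ and points $x_1,\dots,x_J$ let
$$g=\sum_{j=1}^Jg_j,\qquad g_j=2^{-j(s_*-d/p)}f(2^j(\cdot-x_j)).$$
Then $\|g_j\|_p\leq C2^{-js_*}$ and $\|D_hg_j\|_p\leq C2^{-js_*}\min\{1,4^j|h|^2\}$. As $0<s_*<2$, the norm of $g$ in $B^{s_*}_{p,\infty}$ is bounded independently of $J$ and of the points.

On the ball $B(x_j,\frac52\,2^{-j})$ the function $\MM g_j$ has a positive lower bound. If the points are sufficiently far apart, then $\MM g=\MM g_j$ on this ball, since by \eqref{eq:far} all averages of $g$ that reach another summand lie below that bound. For $t\leq2^{-J-1}$, rescaling \eqref{eq:ball} now gives $\|D_{te_d}\MM g\|_p^p\geq cJt^{s_*p}$. So $\MM$ is not bounded on $B^{s_*}_{p,\infty}$.
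\end{proof}

\appendix

\section{An inequality for sequences}\label{sec:app}

Here we prove the inequality used in Proposition \ref{prop:remainder}. For functions $f,v:\Z\to\R$ with $v\geq0$ and $u=f+v$, we define $R_N$ for $N\in\N$ by \eqref{eq:R}. Observe that
\begin{equation}\label{eq:R-facts}
|R_N-D_Nv|\leq\min\{v,|D_Nf|\},\qquad\text{and}\qquad R_N=D_Nu\ \text{ where }|D_Nf|\leq v.
\end{equation}

\begin{lemma}\label{lem:discrete}
Let $n\in\N$, $\eps=2^{-11}n^{-2}$ and $\eta:\Z\to[0,\infty)$. Suppose that for each $j\in\Z$ at least one of the following holds:
\begin{itemize}
\item[(I)] $v(j)\leq\eta(j)$;
\item[(II)] $|D_1f(j)|\leq\eps v(j)$ and $D_1u(j)\geq-\eta(j)$.
\end{itemize}
Then
$$\sum_{|j|\leq n}|R_1(j)|\leq\frac{24}{n^2}\sum_{|i|\leq4n}\big(|R_{2n}(i)|+|R_{8n}(i)|\big)+2^{15}n^3\max_{|j|\leq12n}\eta(j).$$
\end{lemma}

\begin{proof}
\emph{Step 1.} Put $\bar\eta=\max_{|j|\leq12n}\eta(j)$ and $W=\max_{|j|\leq3n}v(j)$. By \eqref{eq:R-facts} we have $|R_1(j)|\leq3W$ for $|j|\leq n$. This proves the assertion if $\eps W\leq\bar\eta$. From now on we assume
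$$\bar\eta<\eps W.$$

Let $|j|\leq12n$. In case (I) we have $D_1v(j)\geq-2\bar\eta$ and $|R_1(j)-D_1v(j)|\leq\bar\eta$. In case (II) we have $R_1(j)=D_1u(j)\geq-\bar\eta$ and $|R_1(j)-D_1v(j)|\leq\eps v(j)$. In both cases,
$$-3\bar\eta\leq R_1(j)\leq D_1v(j)+\eps\max\{W,v(j)\}.$$
It follows that
\begin{equation}\label{eq:abs}
|R_1(j)|\leq R_1(j)+6\bar\eta\leq D_1v(j)+7\eps\max\{W,v(j)\},
\end{equation}
\begin{equation}\label{eq:v-convex}
D_1v(j)\geq-4\eps\max\{W,v(j)\}.
\end{equation}

\emph{Step 2.} Suppose that $v(j)\geq W/8$ for all $|j|\leq3n$. Then (I) fails at these points, so that $R_1(j)=D_1u(j)$ and $|D_1f(j)|\leq\eps W$ there. For $|i|\leq n$, \eqref{eq:fejer} gives $|D_{2n}f(i)|\leq4n^2\eps W\leq v(i)$, and therefore $R_{2n}(i)=D_{2n}u(i)$. By \eqref{eq:fejer} and the first inequality in \eqref{eq:abs},
$$\sum_{|j-i|<2n}(2n-|j-i|)|R_1(j)|\leq R_{2n}(i)+24n^2\bar\eta.$$
We sum over $|i|\leq n$. For each $|j|\leq n$ at least $n$ of these indices satisfy $|j-i|\leq n$. Hence
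$$\sum_{|j|\leq n}|R_1(j)|\leq\frac1{n^2}\sum_{|i|\leq n}|R_{2n}(i)|+72n\bar\eta,$$
which implies the assertion.

\emph{Step 3.} Suppose that $v(a)<W/8$ for some $|a|\leq3n$. From \eqref{eq:abs} and \eqref{eq:fejer} we get
\begin{equation}\label{eq:upper}
n\sum_{|j|\leq n}|R_1(j)|\leq D_{2n}v(0)+28n^2\eps W\leq3W.
\end{equation}
We show that $R_{8n}\geq W/8$ at $n+1$ points. Choose $|b|\leq3n$ with $v(b)=W$. After a reflection we may assume that $a<b$. Let $a\leq i\leq a+n$, put $z=i+8n$, and let $V$ be the maximum of $v$ on $[a,z]$. Then $b<z\leq12n$, and so $V\geq W$.

By \eqref{eq:v-convex}, the sequence $v(j)-2\eps V(j-a)(z-j)$ is convex on $[a,z]$. Since $z-a\leq9n$ and $2\eps(9n/2)^2\leq\frac1{32}$, it follows that
$$v(j)\leq\frac{z-j}{z-a}\,v(a)+\frac{j-a}{z-a}\,v(z)+\frac V{32},\qquad a\leq j\leq z.$$
At a point $j$ with $v(j)=V$ this forces $v(z)\geq\frac{31}{32}V$, because $v(a)<V/8$. At $j=i$ it gives $v(i)\leq(\frac18+\frac18+\frac1{32})V=\frac9{32}V$. By \eqref{eq:R-facts} and $v\geq0$ we conclude that
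$$R_{8n}(i)\geq D_{8n}v(i)-v(i)\geq v(z)-3v(i)\geq\frac V8\geq\frac W8.$$
All these indices $i$ satisfy $|i|\leq4n$. Hence $W\leq\frac8n\sum_{|i|\leq4n}|R_{8n}(i)|$, and \eqref{eq:upper} yields the assertion.
\end{proof}

\end{document}
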